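\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pl}{\mathrm{pl}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\NC}{\mathrm{NC}}

\title[Superconvergence and operator-valued probability theory]{A cumulant point of view on superconvergence\\ in operator-valued probability theory}
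\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the operator-valued semicircular law is rigid. Let $B$ be any tracial von Neumann algebra. Suppose that the free cumulants of order $n\geq 3$ of a family of centred random variables over $B$, viewed as maps between tensor powers of the covariance bimodule, have norm at most $10^{-5(n-2)}$. Then the family generates the same von Neumann algebra over $B$ as the semicircular system with its covariance. The constant depends neither on $B$ nor on the number of variables.
We deduce a multivariate and operator-valued form of the superconvergence theorem of Bercovici and Voiculescu: after finitely many steps, the normalized sums in the free central limit theorem are an invertible change of variables of their limit. For any centred orthonormal self-adjoint $X_1,\dots,X_d$ in a tracial von Neumann algebra, the normalized sums of $N\geq C\|\sum X_i^2\|$ free copies generate the $C^*$-algebra of $d$ free semicircular variables. This threshold is optimal up to the universal constant $C$.
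The proof puts a norm on a PROS of bimodule maps and integrates the moment-cumulant relations along a flow in this PROS.
\end{abstract}
\keywords{operator-valued probability theory, free cumulants, superconvergence, free transport, Appell polynomials, PROS}
\subjclass{46L54, 46L53, 46L10, 60F05}
\maketitle
\tableofcontents

\section{Introduction}

This work asks what the free cumulants of a family of operator-valued random variables say about the operator algebra that the family generates.

\subsection{Motivation and overview}

Free probability over an algebra $B$ is due to Voiculescu \cite{V95}, and Speicher \cite{Sp} described it through cumulants indexed by non-crossing partitions. Extending the scalar theory of Ebrahimi-Fard and Patras \cite{EP}, Gilliers \cite{G} organized $B$-valued moments and cumulants by means of a PROS, that is, a family of operations with several inputs and outputs which compose both horizontally and vertically. The moment-cumulant relations then become a half-shuffle fixed point equation. This theory is formal. In a tracial von Neumann algebra, however, the cumulants of a family determine the algebra it generates. When they vanish beyond order two, this is one of Shlyakhtenko's semicircular algebras \cite{S99}. We prove that all nearby cumulant sequences give the same algebra.

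The main source of such sequences is the central limit theorem. For one bounded scalar variable, Bercovici and Voiculescu \cite{BV} discovered that the limit is approached in a much stronger sense than in classical probability. After finitely many steps, the law of the normalized sum is carried by an interval and has an analytic density, and these densities converge uniformly. This \emph{superconvergence} was extended to unbounded variables and to other limit laws in \cite{W,BWZ}, by methods of one complex variable. For several variables, or over $B$, rates of convergence are known for Cauchy transforms \cite{MaS,BM} and for Stein discrepancies \cite{FN}. There is also a coupling in operator norm inside a larger, non-tracial space \cite{JL}. These results do not identify the algebra generated by the sums.

A noncommuting family has no density. But the conclusion of \cite{BV} implies that the sum is the image of a semicircular variable by a homeomorphism, and this statement makes sense in general: the sums should generate the same algebra as their limit. We prove it for any number of variables and over any tracial $B$, as soon as the cumulants are exponentially bounded. This condition is automatic when $B$ is finite-dimensional and there are finitely many variables, and it cannot be dropped in general. No approximation property is required of the variables. They may generate an algebra without matrix approximations, which exists by \cite{MIP}. Their normalized sums still end up generating a free group factor.

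The closest earlier work is the free monotone transport of Guionnet and Shlyakhtenko \cite{GS}. They showed that a free Gibbs law whose potential is a small analytic perturbation of the quadratic one generates the semicircular algebra. Their method was extended to non-tracial states, planar algebras and graphs \cite{N1,N2,HN}, and to infinitely many variables under decay conditions \cite{NZ}. Convex potentials, including some with amalgamation, are treated in \cite{DGS,JLS}. These results start from a potential or from given conjugate variables, and their estimates depend on the number of variables or on the covariance. Here the only data are the cumulants, the covariance is arbitrary, and the constant is universal. This uniformity is what gives the optimal threshold in the central limit theorem. It is obtained by never contracting all the legs of a tensor, since this is the operation that produces factors of the dimension.

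We use several known ideas. Transport along the Ornstein--Uhlenbeck flow is due to Kim and Milman \cite{KM} in the classical case, and free versions appear in \cite{DGS,JLS}. Conjugate variables, including those of higher order, come from \cite{V98,S00}. The expansion of a variable in them, with cumulants as coefficients, is a Stein identity that is regarded as folklore in \cite{J}, where it is used to bound the free Fisher information. Free Appell polynomials and their product formula are due to Anshelevich \cite{A} in the scalar case, and \cite{EPTZ} gives their shuffle interpretation. Our norm estimate is a Haagerup-type inequality in the spirit of \cite{RX}. Bounding a contracted diagram by reading it as a product of operators is the method of \cite{MS}. The flow is built by Ovsyannikov's classical argument in a scale of Banach spaces.

We only treat bounded variables and tracial states, and we make no attempt to optimize numerical constants.

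\subsection{Operator-valued semicircular systems}

Let $\M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. Let $B\subset\M$ be a unital von Neumann subalgebra and $E:\M\to B$ the trace-preserving conditional expectation. A \emph{centred system} is a $B$-$B$ sub-bimodule $\X\subset\M$ which is stable under the involution and satisfies $E(\X)=0$. For example, $\X$ may be spanned by the sets $BX_iB$, for centred self-adjoint variables $X_i$. For $h\in\X$ we put
\[
\|h\|_B=\max\big(\|E(h^*h)\|,\|E(hh^*)\|\big)^{1/2}.
\]
A \emph{finite basis} of $\X$ is a family $e_1,\dots,e_d\in\X$ such that $h=\sum_ie_iE(e_i^*h)$ for all $h\in\X$. One exists whenever $B$ and $\X$ are finite-dimensional. One also exists for the kernel of $E$ when $B$ is a subfactor of finite index.

Let $\T_0=B$, let $\T_n$ be the $n$-th algebraic tensor power of $\X$ over $B$, and let $\T=\bigoplus_n\T_n$. An elementary tensor $u=u_1\otimes\cdots\otimes u_n$ is a \emph{word} of length $|u|=n$, and $u^*=u_n^*\otimes\cdots\otimes u_1^*$. Words of equal length are paired by
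\[
[b,b']=bb',\qquad [u\otimes h,\,h'\otimes v]=[u\,E(hh'),\,v],\qquad (u,v)=\tau([u,v]),
\]
and words of different lengths are paired to zero. The bilinear form $(\cdot,\cdot)$ is symmetric. The separated completion of $\T_n$ for $\|u\|_2^2=(u^*,u)$ is a Hilbert $B$-bimodule $\Hi_n$. It is the $n$-th Connes tensor power of the covariance bimodule $\Hi_1$, and $\Hi_0=L^2(B)$.

On $\bigoplus_n\Hi_n$ put $\ell(h)w=h\otimes w$ and $s(h)=\ell(h)+\ell(h^*)^*$. The von Neumann algebra $\Gamma(B,\X)$ generated by $B$ and the $s(h)$ is the \emph{semicircular algebra} of $\X$. Its vacuum state is a faithful trace \cite{S99}. For $B=\C$ and $\dim\X=d\geq2$, it is the free group factor $L(\mathbb F_d)$.

The free cumulants are the bimodule maps $\kappa:\T_n\to B$ determined by
\begin{equation}\label{eq:MC}
E(u_1\cdots u_n)=\sum_{\sigma\in\NC(n)}\kappa_\sigma(u).\tag{MC}
\end{equation}
Here $\kappa_\sigma(u)$ is computed by repeatedly replacing the letters of an interval block by their cumulant \cite{Sp}. This is the left half-shuffle equation of \cite{G}. Cumulants add under sums of $B$-free families. The only nonzero cumulant of the $s(h)$ is the covariance $E(hh')$. Since $\tau$ is a trace, $\tau(\kappa_\sigma(u))$ does not change when $\sigma$ and the letters of $u$ are rotated together. Indeed, this is clear for nested moments, and it passes to cumulants by M\"obius inversion.

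\begin{definition}[Defect]
The \emph{defect} $\eps(\X)\in[0,\infty]$ is the least $\eps$ such that
\[
|\tau(\kappa(x\otimes y))|\leq\eps^{k+l-2}\,\|x\|_2\|y\|_2\qquad(x\in\T_k,\ y\in\T_l,\ k,l\geq1,\ k+l\geq3).
\]
\end{definition}

\subsection{Outline}

In Section \ref{sec:pros} we introduce a normed PROS of bimodule maps. The central fact there is Proposition \ref{prop:glue}, on the gluing of two tensors. In Section \ref{sec:appell} we write the product of Appell polynomials in this PROS. In Section \ref{sec:flow} we join the given cumulants to the semicircular ones by a path, and we construct a linear flow along it which conserves all moments. Section \ref{sec:super} contains the main results.

\begin{theorem*}[Theorem \ref{thm:rigid}]
If $\eps(\X)\leq10^{-5}$, there is a trace-preserving isomorphism $\alpha:W^*(B,\X)\to\Gamma(B,\X)$, equal to the identity on $B$, such that $\|\alpha(h)-s(h)\|\leq10^5\eps(\X)\|h\|_B$ for all $h\in\X$.
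\end{theorem*}

Normalized sums of $N$ free copies have defect $\eps(\X)/\sqrt N$. This gives operator-valued superconvergence, Theorem \ref{thm:clt}, whose scalar case reads as follows.

\begin{corollary*}[Corollary \ref{cor:scalar}]
There is a universal constant $C$ with the following property. Let $X_1,\dots,X_d$ be centred orthonormal self-adjoint variables. For every $N\geq C\|\sum_iX_i^2\|$, the normalized sums of $N$ free copies of $(X_1,\dots,X_d)$ generate the $C^*$-algebra and the von Neumann algebra of $d$ free semicircular variables.
\end{corollary*}

We then show that this threshold is optimal. We end with an application to $q$-Gaussian algebras, in finitely or infinitely many variables.

\section{The PROS of planar operators}\label{sec:pros}

We define here a class of bimodule maps which remain bounded when their inputs are turned into outputs, and we show that they can be glued without loss.

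\subsection{Words and contractions}

For words $u=u'\otimes u''$ and $v=v'\otimes v''$ with $|u''|=|v'|=a$, put
\[
u\frown_av=u'[u'',v']\otimes v''.
\]
We omit $a$ when one of the two words is contracted entirely. We write $1_i$ for the identity of $\Hi_i$, or just $1$. The following properties of the Connes tensor product are standard.

Tensoring or contracting with a fixed word, on either side, is a bounded operation on each $\Hi_n$. For $h\in\X$, both $\|h\otimes w\|_2$ and $\|w\otimes h\|_2$ are at most $\|h\|_B\|w\|_2$. For words $w,z$ and a vector $v$,
\begin{equation}\label{eq:adj}
(z,\,v\frown w)=(w\otimes z,\,v),\qquad (z,\,w\frown v)=(z\otimes w,\,v).
\end{equation}
Bounded bimodule maps have a tensor product, with $\|S\otimes T\|\leq\|S\|\|T\|$. The map $S\otimes1$ is defined, with norm at most $\|S\|$, as soon as $S$ is a right module map. A bounded bimodule map has a transpose, defined by $(x,Sy)=(S^tx,y)$. It satisfies $[x,Sy]=[S^tx,y]$ and $(S\otimes T)^t=T^t\otimes S^t$.

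Consequently, an identity proved for words extends by continuity to the case in which one of its arguments is a vector. We use this without further comment.

\subsection{Planar operators}

\begin{definition}[Planar forms and operators]
Let $n\geq2$ and let $f$ be a linear form on $\T_n$ with $f(bu)=f(ub)$ for $b\in B$. A \emph{rotation} of $f$ is a form obtained by permuting the letters of its argument cyclically. We denote by $\|f\|_\pl$ the least $c$ such that
\[
|f'(x\otimes y)|\leq c\,\|x\|_2\|y\|_2
\]
for all rotations $f'$ of $f$, all $0<k<n$ and all $x\in\T_k$, $y\in\T_{n-k}$. The form is \emph{planar} if $\|f\|_\pl<\infty$.

A bimodule map $S:\Hi_l\to\Hi_k$, with $k,l\geq1$, is \emph{planar} if its form $x\otimes y\mapsto(x,Sy)$ is planar. We write $\|S\|_\pl$ for the norm of this form.
\end{definition}

Picture the letters on a circle. Every way of cutting the circle into two nonempty arcs turns a planar form into a planar operator, with the same planar norm. We call these operators \emph{rotations} of one another. The transpose is one of them.

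\begin{proposition}[Gluing]\label{prop:glue}
Let $S:\Hi_l\to\Hi_k$ and $T:\Hi_m\to\Hi_k$ be planar. Then the form $x\otimes y\mapsto(Tx,Sy)$ is planar, with norm at most $\|T\|_\pl\|S\|_\pl$.
\end{proposition}

\begin{proof}
Place the letters of $x\otimes y$ on a circle and cut it at two distinct gaps.

Suppose that no cut separates two consecutive letters of $y$. Then $x=x'\otimes x^0\otimes x''$ with $|x^0|\geq1$, and the arcs are $x^0$ and $x''\otimes y\otimes x'$. The number $(Tx,Sy)$ is the value of a rotation of the form of $T$ on the two vectors $x^0$ and $(1\otimes S\otimes1)(x''\otimes y\otimes x')$. This gives the bound. The case in which no cut separates two consecutive letters of $x$ is symmetric.

Otherwise $x=x'\otimes x''$ and $y=y'\otimes y''$ with four nonempty words, and the arcs are $x''\otimes y'$ and $y''\otimes x'$. By \eqref{eq:adj}, there are rotations $T'$ of $T$ and $S'$ of $S$ such that
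\[
Tx=(T'x')\frown x'',\qquad (z,Sy)=(y',S'(y''\otimes z)).
\]
Contraction with $x''$ on the right commutes with bimodule maps acting on the other legs. Therefore
\[
(Tx,Sy)=\big(y',\,S'(y''\otimes(T'x'\frown x''))\big)
=\big(x''\otimes y',\,(S'\otimes1)(1\otimes T')(y''\otimes x')\big),
\]
which gives the bound again.
\end{proof}

\subsection{Multipliers and fields}

A tensor product of planar operators is usually not planar. It still acts on planar operators, and this leads to the following norm.

\begin{definition}[Multipliers]
For a bimodule map $Z:\Hi_l\to\Hi_k$ with $k,l\geq1$, let $\|Z\|_*$ be the least $c\geq\|Z\|$ such that
\[
\|(1_i\otimes Z\otimes1_j)F\|_\pl\leq c\,\|F\|_\pl
\]
for all $i,j\geq0$ and all planar $F:\Hi_1\to\Hi_{i+l+j}$. We put $\|1_0\|_*=1$.
\end{definition}

The norm $\|\cdot\|_*$ is submultiplicative for composition. It is so for the tensor product as well, because $Z\otimes Z'=(Z\otimes1)(1\otimes Z')$. The maps of finite norm thus form a PROS in the sense of \cite{G}, with tensor product as horizontal product and composition as vertical product.

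\begin{lemma}\label{lem:mult}
Every planar operator $S$ satisfies $\|S\|_*\leq\|S\|_\pl$.
\end{lemma}

\begin{proof}
The form of $(1\otimes S\otimes1)F$ sends $z'\otimes y\otimes z''\otimes h$ to $(z'\otimes S^ty\otimes z'',Fh)$. This equals $(T(z''\otimes h\otimes z'),S^ty)$ for a rotation $T$ of $F$. Apply Proposition \ref{prop:glue}.
\end{proof}

A \emph{field} is a sequence $F=(F_n)_{n\geq1}$ of planar operators $F_n:\Hi_1\to\Hi_n$. The field $\iota$ has the single nonzero component $\iota_1=1_1$. For a field $F$, and for a sequence $v=(v_n)_{n\geq0}$ with $v_n\in\Hi_n$, we put
\[
\nu_\rho(F)=\sum_n\rho^n\|F_n\|_\pl,\qquad \nu_\rho(v)=\sum_n\rho^n\|v_n\|_2 .
\]
Both are Banach norms. We write $\F_\rho$ for the space of sequences $v$ of finite norm, in which $\T$ is dense. For $a+a'<n$, the formula
\begin{equation}\label{eq:rot}
F_n^{[a,a']}(w\otimes h\otimes w')=w\frown F_nh\frown w',\qquad |w|=a,\ |w'|=a',
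\end{equation}
defines a rotation $F_n^{[a,a']}:\Hi_{a+1+a'}\to\Hi_{n-a-a'}$ of $F_n$, by \eqref{eq:adj}.

\section{The algebra of Appell polynomials}\label{sec:appell}

The aim of this section is to express the product of random variables in terms of the PROS just defined. In this section and the next, we assume that $\eps=\eps(\X)\leq10^{-5}$.

For $r\in[0,1]$, consider in the amalgamated free product $\M*_B\Gamma(B,\X)$ the variables
\[
X_r(h)=r\,h+\sqrt{1-r^2}\,s(h).
\]
Let $\M_r$ be the von Neumann algebra they generate with $B$. Thus $\M_1=W^*(B,\X)$ and $\M_0=\Gamma(B,\X)$. Let $\ev_r:\T\to\M_r$ be the homomorphism sending $h$ to $X_r(h)$. The cumulants of $X_r$ are those of $\X$ in order two, and those of $\X$ multiplied by $r^n$ in order $n\geq3$. From now on $\kappa$ denotes these cumulants, and we usually omit the index $r$. A dot stands for the derivative $r\,\partial_r$.

\subsection{Partial partitions}

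A \emph{partial partition} of a word is a non-crossing partition $\sigma$ of a subset of its positions, such that every position in the convex hull of a block belongs to some block. The remaining positions are \emph{free}. Replacing the blocks by their cumulants, innermost first, gives an element $\kappa_\sigma(u)\in\T$ whose letters are the free ones. Define two bimodule maps of $\T$ by
\[
\Psi u=\sum_\sigma\kappa_\sigma(u),\qquad Au=\sum_I(-1)^{\sharp I}\kappa_I(u).
\]
The first sum is over all partial partitions. The second is over those whose blocks are intervals, and its signs are those of the antipode in \cite{G}. By \eqref{eq:MC}, the component of length zero of $\Psi u$ is $E(\ev\,u)$.

\begin{definition}[Appell polynomials]
The \emph{Appell polynomial} of $u\in\T$ is $\pi(u)=\ev(Au)\in\M_r$.
\end{definition}

We have $\pi(h)=X_r(h)$ and $\pi(u^*)=\pi(u)^*$.

\begin{lemma}\label{lem:product}
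We have $\ev=\pi\circ\Psi$, and $E(\pi(u))=0$ if $|u|\geq1$. For words $u^1,\dots,u^p$,
\[
\pi(u^1)\cdots\pi(u^p)=\sum_\sigma\pi\big(\kappa_\sigma(u^1\otimes\cdots\otimes u^p)\big),
\]
where $\sigma$ runs over the partial partitions having no block contained in a single $u^i$.
\end{lemma}

\begin{proof}
Expand $\Psi(Au^1\otimes\cdots\otimes Au^p)$. We obtain a sum of terms $(-1)^{\sharp I}\kappa_\sigma$, where $\sigma$ is a partial partition and $I$ is any set of blocks of $\sigma$ which are intervals contained in a single $u^i$. The sum over $I$ vanishes unless $\sigma$ has no such block. If some block is contained in $u^i$, then an innermost block in its convex hull is an interval contained in $u^i$. So exactly the partial partitions of the statement remain.

For $p=1$ this gives $\Psi A=\mathrm{id}$. Both maps are unitriangular with respect to length, so $A=\Psi^{-1}$. The three assertions follow.
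\end{proof}

\subsection{The Gram operator}

For $k,l\geq1$ define $K_{k,l}:\Hi_l\to\Hi_k$ by $(x,K_{k,l}y)=\tau(\kappa(x\otimes y))$. By rotation invariance,
\[
K_{1,1}=1_1,\qquad K_{k,l}^t=K_{l,k},\qquad \|K_{k,l}\|_\pl\leq\eps^{k+l-2}.
\]
Moreover $\kappa(x\otimes y)=[x,K_{k,l}y]$. The \emph{Gram operator} $G$ has components $G_{0,0}=1_0$ and
\[
G_{a,b}=\sum_{m\geq1}\ \sum_{\substack{k_1+\cdots+k_m=a\\ l_1+\cdots+l_m=b}}K_{k_1,l_1}\otimes\cdots\otimes K_{k_m,l_m}\qquad(a,b\geq1),
\]
the other ones being zero. We have $G_{a,b}^t=G_{b,a}$, and $G$ commutes with the involution.

Each $G_{a,b}$ is a polynomial in $r$. Let $g_{a,b}$ be the sum of the norms $\|\cdot\|_*$ of its coefficients. By Lemma \ref{lem:mult}, for every $\rho\geq2$,
\begin{equation}\label{eq:g}
\sum_{a,b}g_{a,b}\,\rho^{-a-b}\leq\sum_{m\geq0}\Big(\sum_{k,l\geq1}\eps^{k+l-2}\rho^{-k-l}\Big)^m=\sum_{m\geq0}(\rho-\eps)^{-2m}\leq2 .
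\end{equation}

Take $p=2$ in Lemma \ref{lem:product}. The blocks are then nested, and each is the union of an interval of the first word and an interval of the second. Hence $\pi(u)\pi(v)=\pi(u\star v)$, where
\begin{equation}\label{eq:star}
u\star v=\sum_{a,b}u\frown_a(G_{a,b}\otimes1)v=\sum_{a,b}\big((1\otimes G_{b,a})u\big)\frown_bv .
\end{equation}
In particular,
\begin{equation}\label{eq:gram}
\tau(\pi(u)\pi(v))=(u,Gv).
\end{equation}
Since $g_{n,n}\leq2\cdot4^n$, the map $\pi$ extends to $\F_2\to L^2(\M_r)$, with $\|\pi(v)\|_2\leq\sqrt2\,\nu_2(v)$. By \eqref{eq:g} and \eqref{eq:star}, multiplication by a fixed word, on either side, is bounded on $\F_2$. So the identity $\pi(u)\pi(v)=\pi(u\star v)$ and \eqref{eq:gram} hold when one factor is in $\T$ and the other in $\F_2$.

\subsection{A norm estimate}

For $v\in\Hi_n$, let $\|v\|_\op$ be the least $c$ such that $|(w\otimes z,v)|\leq c\|w\|_2\|z\|_2$ for all $0\leq a\leq n$, $w\in\T_a$ and $z\in\T_{n-a}$. We have $\|v\|_2\leq\|v\|_\op=\|v^*\|_\op$. If $B=\C$, the two norms are equal.

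\begin{lemma}\label{lem:norm}
If $c=\sum_n2^n\|v_n\|_\op$ is finite, then $\pi(v)\in\M_r$ and $\|\pi(v)\|\leq2c$. In particular, for a field $F$ and $h\in\X$,
\[
\|\pi(Fh)\|\leq2\,\nu_2(F)\,\|h\|_B .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:adj}, the map $w\mapsto v_n\frown w$ extends to a right module map $v_n^{[a]}:\Hi_a\to\Hi_{n-a}$ of norm at most $\|v_n\|_\op$. By \eqref{eq:g}, the operator
\[
L(v)=\sum_{n\geq a,\ b}\big(v_n^{[a]}G_{a,b}\big)\otimes1
\]
has norm at most $2c$ on $\F_2$. For $w\in\T$ we have $L(v)w=v\star w$, by transposing $G_{a,b}$.

Put $y=\pi(v)\in L^2(\M_r)$. By density, $y\,\pi(w)=\pi(L(v)w)$ in $L^1(\M_r)$ for all $w\in\F_2$. The same holds for $y^*$ and $v^*$. By induction, the affiliated operator $(y^*y)^k$ equals $\pi\big((L(v^*)L(v))^k1\big)$. Its $L^2$ norm is therefore at most $\sqrt2\,(2c)^{2k}$. Letting $k\to\infty$ gives $\|y\|\leq2c$.

For the last assertion, we check that $\|F_nh\|_\op\leq\|F_n\|_\pl\|h\|_B$. The number $(w\otimes z,F_nh)$ is the value of the form of $F_n$ on $w\otimes z\otimes h$. If $|z|\geq1$, we use the arcs $z$ and $h\otimes w$. If $z\in B$, we use the arcs $w$ and $zh$.
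\end{proof}

\section{Transport point of view on the moment-cumulant relations}\label{sec:flow}

The main result of this section is Proposition \ref{prop:flow}. It provides variables in $\M_r$ whose joint moments do not depend on $r$. We first find the velocity of the path of laws, and then write the corresponding derivation in the Appell coordinates.

\subsection{The conjugate field}

The Gram operator is not a small perturbation of the identity, because $G_{n,n}$ may grow exponentially with $n$. We invert it by a nonlinear recursion in the PROS.

\begin{proposition}\label{prop:conj}
There is a field $V=\sum_{j\geq1}r^jV^{(j)}$, commuting with the involution, such that $\sum_j\nu_4(V^{(j)})\leq512\,\eps$ and such that $\xi=\iota-V$ satisfies
\begin{equation}\label{eq:conj}
\tau\big(\pi(\xi h)\,\pi(u)\big)=(h,u)\qquad(h\in\X,\ u\in\T,\ r\in[0,1]).
\end{equation}
\end{proposition}

\begin{proof}
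\emph{The formal solution.} Regard $r$ as a formal variable. Then $G$ is the identity modulo $r$. On a given $\Hi_b$, each coefficient of $G$ has finitely many nonzero components. Hence $\xi=G^{-1}\iota=\sum_m(1-G)^m\iota$ is a formal series with constant term $\iota$. Its coefficients are fields with finitely many components, and they commute with the involution.

\emph{A recursion for $G^{-1}$.} Define, on tensors of positive length,
\[
\widehat\xi=\sum_{n>a\geq0,\ b\geq0}\Big(\xi_n^{[0,a]}(1_1\otimes G_{a,b})\Big)\otimes1 .
\]
Thus $\widehat\xi(h\otimes w)$ collects the terms of $\xi h\star w$ in which some leg of $\xi h$ is not contracted. Since $G\xi h=h$, the other terms add up to $\sum_b(G\xi h)_b\frown_bw=h\frown_1w$, where this is read as zero if $w\in B$. We claim that
\begin{equation}\label{eq:hat}
G\,\widehat\xi=1_1\otimes G .
\end{equation}

For $u,w\in\T$ and $v\in\Hi_n$, we have $(u,G(v\star w))=(Gv,w\star u)$. Indeed, both sides are polynomials in $r$, and both equal $\tau(\pi(u)\pi(v)\pi(w))$ on $[0,1]$. We may therefore substitute the formal series $v=\xi h$, and we get
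\[
\big(u,G(\xi h\star w)\big)=(h,w\star u).
\]
Let $w$ and $u$ be words. The component of length one of $w\star u$ has at most two terms. In the first, $w=w_1\otimes w'$ and the letter $w_1$ survives. This term is $w_1[w',Gu]$, and it contributes $(u,G(h\frown_1w))$. In the second, $u=u'\otimes u_m$ and the letter $u_m$ survives. This term is $[w,Gu']u_m$, and it contributes $(u,h\otimes Gw)$. Subtracting the first contribution from both sides proves \eqref{eq:hat}.

Put $H_0=1_0$ and $H_k=\widehat\xi\,(1_1\otimes H_{k-1})$. By \eqref{eq:hat} and induction, $GH_k=1_k$. So $H_k$ is the restriction of $G^{-1}$ to $\Hi_k$. Applying $G^{-1}$ to $G\iota=\iota+\sum_{k\geq2}K_{k,1}$ gives
\begin{equation}\label{eq:fix}
V=\iota-\xi=\sum_{k\geq2}H_kK_{k,1}.
\end{equation}

\emph{Convergence.} Let $x_J$ be the sum of the norms $\nu_4$ of the coefficients of $\xi$ of order at most $J$. Measure a map with components $Z_m:\Hi_k\to\Hi_m$ by $\sum_m4^m\|Z_m\|_*$, and sum this over the coefficients of order at most $J$. By Lemma \ref{lem:mult} and \eqref{eq:g}, the restriction of $\widehat\xi$ to $\Hi_{1+m}$ has size at most
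\[
4^m\,x_J\sum_{a,b}g_{a,b}4^{-a-b}\leq 4^m\cdot2x_J .
\]
Hence $H_k$ has size at most $(2x_J)^k$. For $k\geq2$, the operator $K_{k,1}$ is a monomial of positive degree in $r$, of planar norm at most $\eps^{k-1}$. So \eqref{eq:fix} yields
\[
x_J\leq4+\sum_{k\geq2}\eps^{k-1}(2x_{J-1})^k,\qquad x_0=4 .
\]
If $x_{J-1}\leq8$, the sum is at most $256\eps/(1-16\eps)\leq512\,\eps$, and so $x_J\leq8$. This proves the bound on $V$.

Finally, $(Gu,\xi h)=(u,h)$ is now an identity between absolutely convergent series. By \eqref{eq:gram}, it is \eqref{eq:conj}.
\end{proof}

By Lemma \ref{lem:norm}, $h\mapsto\pi(Vh)$ is a bimodule map from $\X$ to $\M_r$. It extends to a derivation $\delta:\T\to\M_r$ along $\ev$, which vanishes on $B$:
\[
\delta u=\sum_j\ev(u_{<j})\,\pi(Vu_j)\,\ev(u_{>j}).
\]
Here $u_{<j}$ and $u_{>j}$ are the subwords before and after position $j$. We use the same notation for an interval $J$ of positions, and $u_J$ is the subword it carries.

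\begin{lemma}[Continuity equation]\label{lem:cont}
For $u\in\T$, we have $r\,\partial_rE(\ev_ru)=E(\delta u)$.
\end{lemma}

\begin{proof}
Both sides are bimodule maps, so it is enough to compare traces. By Lemma \ref{lem:product} and \eqref{eq:conj},
\[
\tau(\pi(\xi h)\,\ev\,w)=(h,\Psi w).
\]
The component of length one of $\Psi w$ is $\sum_iE(\ev\,w_{<i})\,w_i\,E(\ev\,w_{>i})$. So the right-hand side is the sum of $\tau(\kappa_\sigma(h\otimes w))$ over the non-crossing partitions in which the first position belongs to a pair. By rotation invariance, $\tau(\ev(u_{<j})\pi(\xi u_j)\ev(u_{>j}))$ is the sum of $\tau(\kappa_\sigma(u))$ over the partitions in which $j$ belongs to a pair.

Since $V=\iota-\xi$, we obtain
\[
\tau(\delta u)=\sum_\sigma m(\sigma)\,\tau(\kappa_\sigma(u)),
\]
where $m(\sigma)$ is the number of positions that do not belong to a pair. Partitions with a singleton contribute zero. For the others, $\kappa_\sigma(u)$ is a monomial of degree $m(\sigma)$ in $r$. We conclude with \eqref{eq:MC}.
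\end{proof}

\subsection{The generator}

Define
\[
\Theta=\sum_{n>a+a'}\ \sum_{b,b'}V_n^{[a,a']}\,(G_{a,b}\otimes1_1\otimes G_{a',b'}),\qquad
\D=\sum_{i,j\geq0}1_i\otimes\Theta\otimes1_j .
\]
Every term of $\Theta$ has at least one input and one output, and $\D$ commutes with the involution. Let $\Theta_{l,k}:\Hi_k\to\Hi_l$ be the components of $\Theta$. For $2\leq\rho\leq4$, Lemma \ref{lem:mult} and \eqref{eq:g} give
\[
\sum_{k,l}\|\Theta_{l,k}\|_*\,\rho^{\,l-k}\leq4\,\nu_\rho(V)/\rho .
\]
On $\Hi_m$, each component can be applied in at most $m$ positions. Also $m\rho^{m-1}(\rho'-\rho)\leq\rho'^m$ for $\rho<\rho'$. Thus $D_r=r^{-1}\D$ satisfies
\begin{equation}\label{eq:D}
\nu_\rho(D_rv)\leq\frac{c}{\rho'-\rho}\,\nu_{\rho'}(v),\qquad c=2048\,\eps,\quad 2\leq\rho<\rho'\leq4 .
\end{equation}
This holds for vectors $v$, and equally for fields. The operator $D_r$ is a power series in $r$, and the same bound holds for the sum of the norms of its coefficients. So it is norm continuous in $r\in[0,1]$.

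\begin{lemma}\label{lem:gen}
For $u\in\T$, we have $\ev(\dot Au)+\delta(Au)=\pi(\D u)$.
\end{lemma}

\begin{proof}
Let $u$ be a word of positive length. From the definition of $A$,
\begin{align}
\ev(\dot Au)&=-\sum_J\pi(u_{<J})\,\dot\kappa(u_J)\,\pi(u_{>J}),\label{eq:a}\\
\delta(Au)&=\sum_j\pi(u_{<j})\,\pi(Vu_j)\,\pi(u_{>j}),\label{eq:b}
\end{align}
where $J$ runs over the nonempty intervals.

Apply Lemma \ref{lem:product} to three words $u',v,u''$ with $|v|\geq1$. We sort the partial partitions into two classes, and we write $u'=x'\otimes y'$ and $u''=y''\otimes x''$ for arbitrary factorizations, with $|y'|=b$ and $|y''|=b'$.

In the first class, some position of $v$ is free. No block can pass over this position. So the blocks form two nested families, one joining $u'$ to $v$ and the other joining $v$ to $u''$. This class contributes $\pi(\Phi(u',v,u''))$, where
\[
\Phi(u',v,u'')=\sum_{b,b'}\ \sum_{a+a'<|v|}x'\otimes\big(G_{a,b}y'\frown v\frown G_{a',b'}y''\big)\otimes x'' .
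\]
In the second class, no position of $v$ is free. The blocks meeting $v$ then cover an interval $y'\otimes v\otimes y''$, and every other block joins $x'$ to $x''$. Let $\theta(y',v,y'')\in B$ be the sum of the $\kappa_\sigma$ over the non-crossing partitions of this interval all of whose blocks meet $v$ without being contained in it. Using Lemma \ref{lem:product} for $x'$ and $x''$, we get
\begin{equation}\label{eq:triple}
\pi(u')\pi(v)\pi(u'')=\pi(\Phi(u',v,u''))+\sum_{b,b'}\pi(x')\,\theta(y',v,y'')\,\pi(x'').
\end{equation}

The left-hand side is continuous in $v\in\F_2$. So is $\Phi$, as one sees by transposing the two Gram operators. Applying $E$ to \eqref{eq:triple} and arguing by induction on $|u'|+|u''|$, we see that $\theta$ is continuous in $v$, with values in $L^2(B)$. Hence \eqref{eq:triple} holds for $v=Vu_j$.

By \eqref{eq:rot}, $\sum_j\Phi(u_{<j},Vu_j,u_{>j})=\D u$. Put $\beta(u)=\sum_j\theta(u_{<j},Vu_j,u_{>j})-\dot\kappa(u)$. Adding \eqref{eq:a} and \eqref{eq:b} gives
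\begin{equation}\label{eq:beta}
\ev(\dot Au)+\delta(Au)=\pi(\D u)+\sum_J\pi(u_{<J})\,\beta(u_J)\,\pi(u_{>J}).
\end{equation}
By Lemma \ref{lem:cont}, the expectation of the left-hand side is $r\,\partial_rE(\pi_r(u))$, which is zero. Also $E(\pi(\D u))=0$, since $\D u$ has no component of length zero. Taking expectations in \eqref{eq:beta}, we find by induction on $|u|$ that $\beta(u)=0$.
\end{proof}

The terms $\theta$ are those in which all the output legs of $V$ are contracted. They would not obey bounds independent of the dimension, and the lemma says that they cancel exactly.

\subsection{The flow}

\begin{proposition}\label{prop:flow}
For each $r_0\in\{0,1\}$, there is a path of fields $F(r)$, $r\in[0,1]$, commuting with the involution and such that
\[
\partial_rF=-D_rF,\qquad F(r_0)=\iota,\qquad \nu_3(F(r)-\iota)\leq5\cdot10^4\,\eps .
\]
If each of $F^1,\dots,F^p$ is one of these two paths and $h_1,\dots,h_p\in\X$, then
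\[
\tau\big(\pi_r(F^1(r)h_1)\cdots\pi_r(F^p(r)h_p)\big)
\]
does not depend on $r$.
\end{proposition}

\begin{proof}
Define
\[
F(r)=\iota+\sum_{m\geq1}(-1)^m\int_{r_0}^r\int_{r_0}^{t_1}\!\cdots\int_{r_0}^{t_{m-1}}D_{t_1}\cdots D_{t_m}\,\iota\ dt_m\cdots dt_1 .
\]
Apply \eqref{eq:D} $m$ times, going from $\rho=4$ to $\rho=3$ in steps of size $1/m$. The $m$-th term has norm $\nu_3$ at most $4(cm)^m/m!\leq4(\mathrm{e}c)^m$. Since $\mathrm{e}c\leq1/2$, the series converges uniformly, and $\nu_3(F(r)-\iota)\leq8\,\mathrm{e}c\leq5\cdot10^4\eps$. The path is continuous for $\nu_3$. It is of class $C^1$ for $\nu_2$, and it solves the equation.

Put $M_r(v^1,\dots,v^p)=\tau(\pi_r(v^1)\cdots\pi_r(v^p))$. For $v^1,\dots,v^p\in\T$, the Leibniz rule and Lemmas \ref{lem:cont} and \ref{lem:gen} give
\begin{equation}\label{eq:int}
M_r(v^1,\dots,v^p)-M_{r'}(v^1,\dots,v^p)=\int_{r'}^r\sum_iM_t(v^1,\dots,D_tv^i,\dots,v^p)\,dt .
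\end{equation}
Call $v$ \emph{good} if $\pi_t(v)$ and $\pi_t(D_tv)$ are bounded in operator norm, uniformly in $t\in(0,1]$. Elements of $\T$ are good, by Lemma \ref{lem:gen} and the bound on $V$. So is $Fh$ for any field with $\nu_3(F)<\infty$, by Lemma \ref{lem:norm} and \eqref{eq:D}. If all the arguments but one are good, both sides of \eqref{eq:int} are continuous in the remaining argument for the norm $\nu_3$. Replacing the arguments one at a time, we extend \eqref{eq:int} to $v^i=F^ih_i$, for fixed fields $F^i$ with $\nu_3(F^i)<\infty$.

By Lemma \ref{lem:norm}, $M_r(F^1h_1,\dots,F^ph_p)$ is multilinear in the fields and bounded for $\nu_2$, uniformly in $r$. It is continuous in $r$, by \eqref{eq:int} and truncation of the fields. The integrand in \eqref{eq:int} is therefore continuous. We may now differentiate $M_r(F^1(r)h_1,\dots,F^p(r)h_p)$ by the chain rule. The derivative is
\[
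\sum_iM_r\big(\dots,(D_rF^i+\partial_rF^i)h_i,\dots\big)=0 .\qedhere
\]
\end{proof}

\section{Operator-valued superconvergence}\label{sec:super}

We now prove the results announced in the introduction. The index $r$ no longer appears outside the first proof.

\subsection{Rigidity of the semicircular law}

\begin{theorem}\label{thm:rigid}
Let $\X$ be a centred system over a tracial von Neumann algebra $B$, with $\eps(\X)\leq10^{-5}$. There is a trace-preserving isomorphism $\alpha:W^*(B,\X)\to\Gamma(B,\X)$, equal to the identity on $B$, such that
\[
\|\alpha(h)-s(h)\|\leq10^5\,\eps(\X)\,\|h\|_B\qquad(h\in\X).
\]
If $B=\C$, or if $\X$ has a finite basis, then $\alpha$ maps $C^*(B,\X)$ onto $C^*(B,s(\X))$.
\end{theorem}

\begin{proof}
Let $F$ and $F'$ be the paths of Proposition \ref{prop:flow} with $F(1)=\iota$ and $F'(0)=\iota$. Put
\[
Y(h)=\pi_0(F(0)h)\in\Gamma(B,\X),\qquad Z(h)=\pi_1(F'(1)h)\in W^*(B,\X).
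\]
These are bimodule maps which commute with the involution. Compare the values $r=1$ and $r=0$ in Proposition \ref{prop:flow}. The families $(h,Z(h))_{h\in\X}$ and $(Y(h),s(h))_{h\in\X}$ have the same joint moments, with arbitrary coefficients from $B$ inserted. Together with $B$, the first family generates $W^*(B,\X)$ and the second generates $\Gamma(B,\X)$. The traces are faithful, so there is a trace-preserving isomorphism $\alpha$, equal to the identity on $B$, with
\[
\alpha(h)=Y(h),\qquad \alpha(Z(h))=s(h).
\]
The norm estimate is Lemma \ref{lem:norm} applied to the field $F(0)-\iota$.

For the last assertion, we must show that $Y(h)\in C^*(B,s(\X))$ and $Z(h)\in C^*(B,\X)$. Both are norm convergent sums of terms $\pi(v)$, where $v\in\Hi_n$ and $\|v\|_\op<\infty$. If $B=\C$, then $v$ is a limit of elements of $\T_n$ for $\|\cdot\|_\op=\|\cdot\|_2$, and Lemma \ref{lem:norm} applies. If $(e_i)$ is a finite basis, then $v=\sum_ww\,[w^*,v]$, where $w$ runs over the words of length $n$ in the $e_i$. The coefficients lie in $B$, because $\|vb\|_2\leq\|v\|_\op\|b\|_2$ for $b\in B$. So $\pi(v)$ is a polynomial.
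\end{proof}

\subsection{The central limit theorem}

\begin{lemma}\label{lem:basis}
If $\X$ has a finite basis $(e_i)$ and $R=\|\sum_ie_ie_i^*\|^{1/2}$, then $\eps(\X)\leq2^{12}R$.
\end{lemma}

\begin{proof}
We may assume $\X\neq0$. Let $m_k:\T_k\to L^2(\M)$ be the multiplication map. For $u\in\T_k$ we have $u=\sum_ie_i\otimes u^i$, where $u^i=e_i^*\frown_1u$ and $\sum_i\|u^i\|_2^2=\|u\|_2^2$. Hence
\[
\|m_ku\|_2\leq R\Big(\sum_i\|m_{k-1}u^i\|_2^2\Big)^{1/2}.
\]
As $m_1$ is isometric, this gives $R\geq1$ and $\|m_k\|\leq R^{k-1}$.

Let $x,y$ be of positive lengths with sum $n$, and let $\sigma\in\NC(n)$. Let $E_\sigma(x\otimes y)$ be the nested moment associated with $\sigma$. A block of size $p$ contained in $x$ or in $y$ is evaluated by a map $1\otimes Em_p\otimes1$, of norm at most $R^{p-1}$. The other blocks are nested. One with $p$ positions in $x$ and $q$ in $y$ contributes a tensor factor $m_p^tm_q$, of norm at most $R^{p+q-2}$. There is either a block of the second kind or two blocks of the first kind. Thus
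\[
|\tau(E_\sigma(x\otimes y))|\leq R^{n-2}\|x\|_2\|y\|_2 .
\]
The cumulant is obtained from the $E_\sigma$ by M\"obius inversion, with at most $4^n$ terms and coefficients bounded by $4^n$ \cite{NS}. Finally, $16^n\leq2^{12(n-2)}$ for $n\geq3$.
\end{proof}

Let $h\mapsto h^{(k)}$, $k\geq1$, be copies of $\X$ which are free over $B$. Put
\[
S_N(h)=N^{-1/2}\big(h^{(1)}+\cdots+h^{(N)}\big).
\]

\begin{theorem}[Superconvergence]\label{thm:clt}
Suppose that $L=\eps(\X)$ is finite. For every $N\geq10^{10}L^2$, there is a trace-preserving isomorphism $\alpha_N:W^*(B,S_N(\X))\to\Gamma(B,\X)$, equal to the identity on $B$, such that
\[
\|\alpha_N(S_N(h))-s(h)\|\leq10^5\,L\,N^{-1/2}\,\|h\|_B .
\]
If $\X$ has a finite basis $(e_i)$, then $L\leq2^{12}\|\sum_ie_ie_i^*\|^{1/2}$, and $\alpha_N$ maps $C^*(B,S_N(\X))$ onto $C^*(B,s(\X))$. This applies in particular to every finite family of centred self-adjoint variables over a finite-dimensional algebra $B$.
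\end{theorem}

\begin{proof}
The map $S_N$ preserves the covariance, and it multiplies the cumulant of order $n$ by $N^{1-n/2}$. So $S_N(\X)$ has defect $L/\sqrt N$, and $S_N$ sends a finite basis to a finite basis. Apply Theorem \ref{thm:rigid} and Lemma \ref{lem:basis}.
\end{proof}

\begin{corollary}\label{cor:scalar}
Let $C=10^{10}\cdot2^{24}$. Let $X_1,\dots,X_d\in\M$ be self-adjoint, with $\tau(X_i)=0$ and $\tau(X_iX_j)=\delta_{ij}$. Let $s_1,\dots,s_d$ be free standard semicircular variables. If $N\geq C\|\sum_iX_i^2\|$, there is a trace-preserving isomorphism of unital $C^*$-algebras
\[
C^*\big(S_N(X_1),\dots,S_N(X_d)\big)\cong C^*(s_1,\dots,s_d),
\]
which extends to the von Neumann algebras. In particular, every self-adjoint polynomial in the $S_N(X_i)$, of any degree, has connected spectrum. The same conclusions hold for $pX_1p,\dots,pX_dp$ in $p\M p$, if $p$ is a nonzero projection free from the $X_i$ and $1/\tau(p)\geq C\|\sum_iX_i^2\|$.
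\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{thm:clt} with $B=\C$. Each $s_i$ is a continuous function of a Haar unitary, so $C^*(s_1,\dots,s_d)$ embeds in $C_r^*(\mathbb F_d)$. The latter has no nontrivial projection \cite{PV}, whence the second assertion.

For the third, put $t=1/\tau(p)$. The cumulant of order $n$ of the variables $\sqrt t\,pX_ip$ is $t^{1-n/2}$ times that of the $X_i$ \cite[Theorem 14.10]{NS}. We conclude as in Theorem \ref{thm:clt}.
\end{proof}

\begin{proposition}[Optimality]
For every $d\geq2$ there is a tuple as in Corollary \ref{cor:scalar}, with $\sum_iX_i^2=d$, for which the $C^*$-algebras are not isomorphic for any $N\leq d$. For this tuple, the bound of order $\sqrt{d/N}$ in Theorem \ref{thm:clt} is optimal as well.
\end{proposition}

\begin{proof}
Take $\M=\C^{d+1}$ with the uniform trace, and let $(X_i)$ be a self-adjoint orthonormal basis of the centred elements. Then $\sum_iX_i^2=d$. Let $p$ be a minimal projection and $a=\tau(p)=1/(d+1)$.

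For $N\leq d$, the sum $p^{(1)}+\cdots+p^{(N)}$ has a free binomial law. This law has an atom of mass $1-Na>0$ at zero, and the rest of it lies to the right of $\big(\sqrt{1-a}-\sqrt{a(N-1)}\big)^2>0$ \cite[Example 3.6.7]{VDN}. The spectrum of the sum is disconnected, which proves the first claim.

Let $h$ be $p-a$ normalized in $L^2$. Then $\tau(S_N(h)^3)=(d-1)/\sqrt{dN}$, while $\tau(s(h)^3)=0$. If $\|y-s(h)\|\leq\gamma\leq1$, then $|\tau(y^3)|\leq19\gamma$. So any trace-preserving $\alpha_N$ satisfies
\[
\|\alpha_N(S_N(h))-s(h)\|\geq\min\Big(1,\frac{d-1}{19\sqrt{dN}}\Big).\qedhere
\]
\end{proof}

\begin{remark}
For general $B$, the hypothesis $\eps(\X)<\infty$ cannot be removed. Consider the group $\langle b,u\mid bu^2=u^2b\rangle$, which is the amalgam of $\mathbb Z^2=\langle b,u^2\rangle$ and $\langle u\rangle$ over $\langle u^2\rangle$. Let $B$ be generated by $b$, and let $\X$ be spanned by $BXB$, where $X=u+u^*$.

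Then $E(XaX)=2\tau(a)$ for $a\in B$. So each $\Hi_n$ with $n\geq1$ is a multiple of the coarse bimodule, and it contains no nonzero vector commuting with $B$. On the other hand, $(u^{(1)})^2$ commutes with $B$, is orthogonal to $B$, and has inner product $1/N$ with $S_N(X)^2$. Its conditional expectation onto $W^*(B,S_N(X))$ is therefore nonzero, commutes with $B$ and is orthogonal to $B$. Thus no trace-preserving isomorphism with $\Gamma(B,\X)$ over $B$ exists, for any $N$.
\end{remark}

\subsection{Mixed $q$-Gaussian algebras}

Theorem \ref{thm:rigid} also applies to families which are not sums. Let $(q_{ij})$ be a real symmetric matrix indexed by a finite or countable set, with $\sup|q_{ij}|<1$. Bo\.zejko and Speicher \cite{BS} constructed bounded self-adjoint variables $X_i$ in a tracial von Neumann algebra with the following moments. The moment $\tau(X_{i_1}\cdots X_{i_m})$ is a sum over the pairings which join equal indices. Each crossing between two chords with indices $i$ and $j$ carries the weight $q_{ij}$.

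\begin{corollary}\label{cor:q}
If $Q=\sup_i\big(\sum_jq_{ij}^2\big)^{1/2}\leq10^{-13}$, then the $X_i$ generate the same $C^*$-algebra and the same von Neumann algebra as a free semicircular family with the same index set. In particular, this holds for $d$ $q$-Gaussian variables as soon as $|q|\sqrt d\leq10^{-13}$.
\end{corollary}

\begin{proof}
The weights are multiplicative over the connected components of the crossing graph. So the free cumulants are given by the same sums, restricted to connected pairings \cite{L}. Fix a connected pairing with $n\geq2$ chords and $\mathrm{cr}$ crossings, so that $\mathrm{cr}\geq n-1$. Cut its positions into two nonempty arcs. By connectedness, some chord joins the two arcs.

Fix the indices $\mathbf t$ of the chords joining the two arcs, and let $\mathbf x$ denote the indices of the other chords. Let $w(\mathbf t,\mathbf x)$ be the weight. Choose a spanning forest of the crossing graph whose roots are the joining chords. Bound by $Q$ the weights of the crossings outside the forest, and sum over $\mathbf x$ starting from the leaves. This gives $\sum_{\mathbf x}w(\mathbf t,\mathbf x)^2\leq Q^{2\,\mathrm{cr}}$. By the Cauchy--Schwarz inequality, first in $\mathbf x$ and then in $\mathbf t$, the bilinear form defined by this pairing has norm at most $Q^{\mathrm{cr}}$.

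The sum of $2^{-\mathrm{cr}}$ over all pairings of $2n$ points is a moment of a $q$-Gaussian variable with $q=1/2$. This variable has norm $\sqrt8$, so the sum is at most $8^n$. The cumulant of order $2n$ therefore has planar norm at most
\[
(2Q)^{n-1}8^n\leq(128\,Q)^{n-1}.
\]
Hence the span of the $X_i$ has defect at most $\sqrt{128\,Q}\leq10^{-5}$, and Theorem \ref{thm:rigid} applies.
\end{proof}

For $d$ $q$-Gaussian variables, the isomorphism was proved in \cite{GS} for $|q|$ below a threshold depending on $d$. Corollary \ref{cor:q} shows that a constant multiple of $d^{-1/2}$ suffices. Some dependence on $d$ is to be expected, since the isomorphism fails for $d=\infty$ and $q\neq0$ \cite{C}. For infinitely many variables, the corollary requires no decay along the diagonal, in contrast with \cite{NZ}. For example, it covers small translation-invariant matrices of finite range.

\end{document}
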